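\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Eis}{\mathrm{Eis}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\val}{val}

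\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{Not}[theorem]{Notation}
\newtheorem{Remark}[theorem]{Remark}

\title{A relative Kazhdan--Lusztig isomorphism for split symmetric spaces of types $A$, $D$, $E$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the symmetric space of the Chevalley involution of a split self-dual $p$-adic group, such as $GL_n/O_n$ or $E_8/D_8$. We compute the multiplicity on $X$ of every irreducible representation with an Iwahori fixed vector, and all higher Ext groups, in terms of its Langlands parameter. The reason is that the Hecke module $S(X)^I$ corresponds, on the space of parameters, to the tensor square of the sheaf attached to the metaplectic Gelfand--Graev module. All spherical roots of $X$ are of type $N$, so these spaces lie outside the conjectures of Ben-Zvi, Sakellaridis and Venkatesh. We also show that for every involution of a split adjoint group, $S(X)^I$ is generated by the open Borel orbit.
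\end{abstract}

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$ with $p$ odd. Write $O$ for its ring of integers, $\varpi$ for a uniformizer and $q$ for the size of the residue field.

Fix a split connected reductive $F$-group $\mathbf G$ with an involution $\sigma$, and put $\mathbf X=\mathbf G/\mathbf G^\sigma$. Plain letters denote $F$-points. The set $X$ is a finite union of symmetric spaces $G/H_j$. If $S(X)$ is its Schwartz space and $\pi$ is admissible, then
$$\Hom_G(S(X),\pi)=\bigoplus_j\Hom_{H_j}(\pi^\vee,\CC).$$

Let $I$ be an Iwahori subgroup and $\He$ its Hecke algebra. We identify representations generated by their $I$ fixed vectors with $\He$-modules. For them, the distinction problem asks for the maps out of $M=S(X)^I$. Shtotland \cite{Sh1} found a basis of $M$ and the action of the Iwahori--Matsumoto generators on it. To read off multiplicities one needs a second description of $M$, in terms of the dual group, like the one Kazhdan and Lusztig \cite{KL} gave for $\He$.

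Such a description is proved in \cite{Sh3} for $GL_{2n}/Sp_{2n}$. It is conjectured there when $H$ is split and $T^*\mathbf X$ is hyperspherical in the sense of \cite{BZSV}. That assumption excludes spherical roots of type $N$. Here we treat the opposite extreme, where all the roots are of type $N$, and we solve the distinction problem for these spaces on the whole Iwahori block.

\subsection{Main results}

Let $\mathbf B=\mathbf T\mathbf U$ be the Borel subgroup that defines $I$. Put $Y=X_*(\mathbf T)$ and $T^0=\mathbf T(O)$, and let $\Theta\cong\CC[Y]$ be the Bernstein subalgebra of $\He$. The projection $M\to S(X)_U^{T^0}$ is bijective. Let $M^\circ\subset M$ correspond to the functions supported on the $F$-points of the open $\mathbf B$-orbit. We impose the following condition, which is automatic for adjoint groups.
\begin{itemize}
\item[(Z)] The center $\mathbf Z$ and its subgroup $\mathbf Z^-=\{z\mid\sigma(z)=z^{-1}\}$ are connected.
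\end{itemize}

\begin{theorem}\label{A}
For any involution satisfying (Z), we have $M=\He M^\circ$, and every associated prime of the $\Theta$-module $M$ has dimension equal to the rank of $\mathbf X$.
\end{theorem}

Call $\mathbf G$ \emph{self-dual} if $\mathbf Z$ is connected and $Y$ has a unimodular symmetric bilinear form $(\ ,\ )$ that identifies each coroot with its root. Examples are $GL_n$, $E_8$, the Levi subgroups of $E_8$, and the Levi subgroup of type $D_n$ in a half-spin group of rank $8m>n$. So every simply-laced type occurs. In the remaining theorems $\mathbf G$ is self-dual and $\sigma$ is a Chevalley involution, meaning that it inverts a maximal torus.

Let $\Gamma=\CC[\frac12Y]$, with basis $e^\nu$ and with $\Theta$ acting by multiplication. For a simple root $\alpha$ put $z=e^\alpha$, $a=(\nu,\alpha)$ and
\begin{equation}\label{gamma}
T_\alpha e^\nu=\kappa_a\,e^{s_\alpha\nu}+(q-1)\frac{1-z^{-\lceil a\rceil}}{1-z^{-1}}\,e^\nu,\qquad
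\kappa_a=\begin{cases}-1&a\in\Z,\\ q^{1/2}&a\notin\Z.\end{cases}
\end{equation}
This is the metaplectic $\He$-module of \cite{SSV}. Up to normalization it is the Iwahori part of the Gelfand--Graev representation of a double cover of $G$ \cite{GGK}, although we only use (\ref{gamma}). In Definition \ref{fusion} we introduce a fusion product $\star$ of $\He$-modules.

\begin{theorem}\label{B}
There is an isomorphism of $\He$-modules $S(X)^I\cong\Gamma\star\Gamma$.
\end{theorem}

\begin{Not}
Let $s$ be a semisimple element of the dual group $\check G$, with centralizer $\check G_s$, and let $V_s=\{N\in\check{\mathfrak g}\mid\mathrm{Ad}(s)N=qN\}$. Let $\Spr_s$ be the direct image on $V_s$ of the constant sheaf on the variety of pairs $(N,\fb)$, where $\fb$ is an $s$-stable Borel subalgebra containing $N$.

The completion of $\He$ at $s$ is the completion of $\Ext^*_{\check G_s}(\Spr_s,\Spr_s)$. The irreducible modules $\pi$ with central character $s$ correspond to the simple summands $IC_\pi$ of $\Spr_s$. The stalk $\nabla_N$ of $\Spr_s$ at $N$ is an $\He$-module with a commuting action of $A_N=\pi_0(Z_{\check G}(s,N))$. The nonzero modules $\nabla_{N,\chi}=\Hom_{A_N}(\chi,\nabla_N)$, for $\chi$ irreducible, are the contragredients of the standard modules. Every irreducible tempered module is one of them.

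We regard each $IC_\pi$ as a pure complex of Hodge modules of weight $0$, and put
$$\WW_s=\bigoplus_\pi\Hom_\He(\Gamma,\pi)\otimes IC_\pi,\qquad \Wh_N=\Hom_\He(\Gamma,\nabla_N).$$
\end{Not}

Our main result is the following relative Kazhdan--Lusztig isomorphism.

\begin{theorem}\label{C}
The completion of $S(X)^I$ at $s$ is isomorphic to the completion of
$$\Ext^*_{\check G_s}(\WW_s\otimes\WW_s,\Spr_s).$$
\end{theorem}

It determines all the multiplicities.

\begin{theorem}\label{D}
\begin{enumerate}
\item For every irreducible $\pi$ with central character $s$ and every $i\geq0$,
$$\dim\Ext^i_G(S(X),\pi)=\sum_k\big[\mathrm{gr}^W_k\,{}^pH^{k+i}(\WW_s\otimes\WW_s):IC_\pi\big].$$
\item If $\nabla_{N,\chi}\neq0$, then $\Ext^i_G(S(X),\nabla_{N,\chi})=0$ for $i>0$, and
$$\Hom_G(S(X),\nabla_{N,\chi})\cong\Hom_{A_N}(\chi,\Wh_N\otimes\Wh_N).$$
\end{enumerate}
\end{theorem}

In part 1, $\mathrm{gr}^W$ refers to the weight filtration on perverse cohomology. The space $\Wh_N$ is computed by Springer theory, see (\ref{wh}). For instance, if $s$ has trivial compact part, then $\Wh_N=\Hom_W(\CC[Y/2Y],H^*(\B_N))$, where $\B_N$ is the Springer fiber.

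\begin{Remark}
For other involutions, and for groups that are not self-dual, we prove only Theorem \ref{A}. In particular we do not obtain multiplicity formulas in types $B,C,F,G$.
\end{Remark}

\subsection{Methods of proof}

The relations of \cite{Sh1} allow us to push an Iwahori orbit towards infinity in the building, unless $\sigma$ fixes its chamber. This gives Theorem \ref{A}, which shows that $M$ is determined by its functional equations in rank one. Each of these involves a product of two $L$-factors. A two-coloring of the Dynkin diagram sorts the factors into two commuting families, and each family is a copy of $\Gamma$.

On the dual side we study the equivariant homology of the variety of triples $(x_1,x_2,\fb)$ with $x_1,x_2$ nilpotent and $x_1+x_2\in\fb$. Generically it computes the fusion product. The main step is to show that the part cut out by two copies of $\Gamma$ is torsion free and is generated by the diagonal class. The instability stratification shows that a failure would produce a discrete series module inside a certain permutation representation of $W$. Only spherical nilpotent orbits contribute to $\Gamma$, and a Hilbert series estimate then excludes such a module.

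\subsection{Structure of the paper}

Section 2 collects background and defines the fusion product. Theorem \ref{A} is proved in Section 3 and Theorem \ref{B} in Section 4. Section 5, which is independent of these two, gives the geometric description of the fusion product. In Section 6 we deduce Theorems \ref{C} and \ref{D}. Section 7 contains examples.

\subsection{Related works}

The closest earlier work is \cite{Sh3}. It also translates distinction into a question on Ext groups of sheaves, and uses weights to obtain a necessary condition. Boisseau \cite{Bo} settles distinction of unramified representations of Arthur type, for unramified symmetric varieties without roots of type $N$. The Steinberg representation is treated in \cite{WZ,Sh2}, and \cite{WZ} includes $GL_n/O_n$.

Jacquet \cite{Ja} predicted a relation between orthogonal periods and Whittaker models on the double cover of $GL_n$; see \cite{CO} for Eisenstein series on $GL_3$. Theorem \ref{B} is a local form of this prediction. The Weyl group action behind (\ref{gamma}) is due to Chinta and Gunnells \cite{CGu}.

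The Paley--Wiener theorem of \cite{DHS} describes $S(X)$ through relatively cuspidal data and scattering operators. Theorem \ref{A} can be read as saying that only the most continuous term meets the Iwahori block; our proof is direct. The use of Borel orbits and rank one functional equations follows \cite{Sa}.

A module over three Hecke algebras, analogous to the one in Section 5, is studied on the automorphic side in \cite{Saf}. Torsion freeness and generation theorems of a similar kind are known for cohomological Hall algebras \cite{SV}. The group $W'$ in Proposition \ref{ss} is a version of Knop's little Weyl group \cite{Kn}. For homological consequences of purity in Ext algebras, see \cite{Ka}.

\section{Notations and Preliminaries}

\subsection{The Iwahori Hecke algebra and the fusion product}

We use left modules. For dominant $\lambda\in Y$ put $\theta_\lambda=q^{-l(\lambda)/2}T_{\lambda(\varpi)}$. For a simple root $\alpha$ write $z=\theta_{\alpha^\vee}$. Let $K$ be the fraction field of $\Theta$. After inverting its nonzero central elements, $\He$ becomes $K\rtimes W$. We denote the group elements by $\tau_w$ and normalize them by
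\begin{equation}\label{tau}
T_\alpha+1=\frac{q-z^{-1}}{1-z^{-1}}\,(1-\tau_\alpha).
\end{equation}

\begin{defn}\label{fusion}
Let $M_1,M_2$ be $\He$-modules that are finitely generated and projective over $\Theta$. Let $\tau_w$ act on $K\otimes_\Theta M_1\otimes_\Theta M_2$ diagonally. The \emph{fusion product} $M_1\star M_2$ is the $\He$-submodule generated by $M_1\otimes_\Theta M_2$.
\end{defn}

Let $P=LU_P$ be a standard parabolic subgroup and $V$ a smooth representation. The map $V^I\to V_{U_P}^{I\cap L}$ is bijective. It is linear over the Hecke algebra of $L$ when the Jacquet module is normalized \cite{BK}.

\subsection{Iwahori orbits}

A point $x\in X$ defines an involution $\sigma_x$, whose fixed group is the stabilizer $G_x$. Let $\C$ be the chamber of $I$ in the reduced building. The map $g\mapsto g^{-1}x$ matches the $G_x$-orbits of colored chambers $gI$ with the $I$-orbits on $Gx$. Let $l_\sigma$ be the gallery distance from $g\C$ to $\sigma_x(g\C)$.

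\begin{theorem}[{\cite[Propositions 3.1, 4.1, Theorem 5.3]{Sh1}}]\label{source}
Every chamber lies in a $\sigma_x$-stable apartment. Consider two adjacent chambers of such an apartment, with the same color, whose common wall is not $\sigma_x$-stable. Their lengths $l_\sigma$ differ, and a generator $T_s$ takes the characteristic function of the shorter orbit to that of the longer one. Elements of length zero change the color.
\end{theorem}

All these elements of $\He$ are invertible.

\subsection{Graded Hecke algebras and Springer theory}\label{graded}

Let $R$ be a complex connected reductive simply-laced group. In this subsection and in Section 5, the symbols $\fr,\ft,W,\Phi,\N,\B$ denote its Lie algebra, Cartan subalgebra, Weyl group, roots, nilpotent cone and flag variety. Roots have squared length $2$.

Put $\AAA=\CC[\ft][r]$. The graded Hecke algebra $\HH=\AAA\otimes\CC[W]$ has the relations $s_\alpha\xi-s_\alpha(\xi)s_\alpha=r\langle\xi,\alpha^\vee\rangle$ for $\xi\in\ft^*$. Put
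$$\tau_\alpha=(r+\alpha)^{-1}(r-\alpha s_\alpha),$$
and define $\star$ as before. For a representation $E$ of $W$ let $\PP_E=\HH\otimes_{\CC[W]}E$.

Let $\Spr$ and $\Gr$ be the direct images of the constant sheaves under the Springer map $\tilde\N\to\N$ and the Grothendieck map $\tilde\fr\to\fr$. Let $\bar R=R\times\mathbb G_m$, where $(s,r)\in\mathrm{Lie}\,\bar R$ fixes $x\in\fr$ when $[s,x]=rx$. The $\bar R$-equivariant Ext algebra of either complex is $\HH$ \cite{L2,EM}.

We take the roots of $\fb$ to be positive, and let $W$ act on $\Gr$ by deck transformations. Then $H^0(\B_x)$ is trivial. In $H^{\bar R}_*(\B)=\AAA\cdot[\B]$ the class $[\B]$ is a sign vector, so $\tau_w$ acts through the usual action of $w$ on $\AAA$. Homology always means Borel--Moore homology. Put $\Spr_E=\Spr\otimes_WE$ and $\Gr_E=\Gr\otimes_WE$.

We use the following facts.
\begin{itemize}
\item[(S1)] If $x$ is a nilpotent element of a Levi subalgebra $\mathfrak l$, then $H^*(\B_x)\cong\Ind_{W_L}^WH^*(\B^L_x)$ as ungraded representations \cite{L4}.
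\item[(S2)] Let $R$ be semisimple. Suppose an irreducible $\HH$-module with $r=1$ has real weights, all negative on the fundamental weights. Then it is a discrete series, and its restriction to $W$ is a summand of $H^*(\B_N)\otimes\sgn$ for a distinguished $N$ \cite{KL,L2}.
\item[(S3)] A regular nilpotent element of a Levi subalgebra of type $A_1\times\dots\times A_1$ has a spherical orbit \cite{Pa}. Its centralizer in the adjoint group is connected \cite[\S13.1]{Ca}.
\end{itemize}

For an irreducible $E$, let $b(E)$ be the least degree in which it occurs in $\CC[\ft]$.

\begin{lemma}\label{numbers}
Let $R$ be simple, of rank $\ell$ and Coxeter number $h$. Let $N$ be distinguished and let $E$ be a constituent of $H^*(\B_N)$.
\begin{enumerate}
\item If $\ell\geq2$, then $b(E)<(|\Phi^+|-\ell)/2$.
\item In types $A_1$, $D$ and $E$ we have $b(E)+\ell<2\lceil|\rho|^2/(h-1)\rceil$.
\end{enumerate}
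\end{lemma}

\begin{proof}
The Springer correspondence attaches $E$ to an orbit whose closure contains $N$. We use its description in \cite[\S13.3]{Ca}, and the formula $|\rho|^2=h\dim\fr/12$.

In type $A$ we have $b(E)=0$. For $D_4,E_6,E_7,E_8$ the tables give $b(E)\leq1,5,13,32$. The first assertion requires $b(E)<4,15,28,56$, and the second requires $b(E)<2,10,17,36$.

In type $D_\ell$ with $\ell\geq5$, let $N$ have $k$ Jordan blocks. Then $k$ is even and $k^2\leq2\ell$, so $3k+4\leq2\ell$. Larger orbits have at most $k$ blocks. Hence $E$ is labeled by two partitions $\beta,\gamma$ with at most $k/2$ parts each, and
$$b(E)=2\sum_i(i-1)(\beta_i+\gamma_i)+\min(|\beta|,|\gamma|)\leq(k-1)\ell/2.$$
This is less than $\ell(\ell-2)/2$. Also $(k+1)\ell/2\leq\ell(2\ell-1)/6<2|\rho|^2/(h-1)$.
\end{proof}

\section{Generation by the open orbit}

In this section we prove Theorem \ref{A}.

For a standard parabolic $P=LU_P$, let $X_P$ be the set of $x$ for which $\sigma_x(P)$ is opposite to $P$. Let $X_L$ be the subset where it is the standard opposite. Suppose these sets are nonempty. Then $\mathbf X_P\cong\mathbf U_P\times\mathbf X_L$ is the open $\mathbf P$-orbit, and $\mathbf X_L$ is a symmetric variety for $\mathbf L$ of the same rank as $\mathbf X$ (see \cite{HW}).

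Condition (Z) passes to $\mathbf X_L$. Indeed, for a torus, connectedness of the inverted subgroup means vanishing of $H^1(\langle\sigma\rangle,-)$. This holds for $\mathbf Z$. It also holds for $Z(\mathbf L)/\mathbf Z$, whose characters have a basis permuted by $-\sigma_x$, namely the simple roots outside $L$.

Let $M_L\subset M$ correspond to $S(X_P)_{U_P}^{I\cap L}$. It is an unramified twist of $S(X_L)^{I\cap L}$, and its open orbit part is $M^\circ$. It contains every element of $M$ supported in $X_P$.

Call an orbit $Ix$ \emph{fixed} if $\sigma_x$ fixes $\C$ pointwise.

\begin{lemma}\label{push}
If $Ix$ is not fixed, there are orbits $Iy$ of arbitrarily large length $l_\sigma$ such that $\He1_{Ix}=\He1_{Iy}$ and $Iy\subset X_P$ for some $P\neq G$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_x$ and choose a $\sigma$-stable apartment $\mathcal A\supset\C$. Take a generic point $c\in\C$. The vector $\nu=c-\sigma c$ is nonzero and generic in the $(-1)$-eigenspace of $\sigma$.

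A $\sigma$-stable wall is given by an affine root $a$ with $a\circ\sigma=\pm a$. The walls with the plus sign are exactly the walls parallel to $\nu$. For the minus sign, $a(c+t\nu)=(1+2t)a(c)$. Let $D$ be the component containing $c$ of the complement of all $\sigma$-stable walls. By Theorem \ref{source}, all colored chambers in $D$ generate the same submodule.

Choose $g$ carrying the standard apartment to $\mathcal A$, so that the parabolic $P$ attached to the direction $g^{-1}\nu$ is standard. After a translation, $g\C$ is within bounded distance of $c+t\nu$. After reflections in walls parallel to $\nu$, it is in addition on the same side of these walls as $c$. Neither operation changes $g^{-1}\nu$. For large $t$ we get $g\C\subset D$. Moreover, if $c'$ is an interior point of $g\C$, then $c'-\sigma c'$ defines the same parabolic $P'=gPg^{-1}$ as $\nu$.

Let $\gamma$ be the ray in $\mathcal A$ that continues the segment from $\sigma c'$ to $c'$. For $i\in gIg^{-1}$, the ray $i\gamma$ has the same germ at $c'$. So $\sigma(i\gamma)\cup[\sigma c',c']\cup i\gamma$ is a local geodesic, hence a geodesic line. Its ends are antipodal, which means that $iP'i^{-1}$ is opposite to its image under $\sigma$. Thus $Iy\subset X_P$ for $y=g^{-1}x$.
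\end{proof}

\begin{lemma}\label{nocusp}
Suppose that $\sigma$ is nontrivial on $\mathbf G_{ad}$. An $\He$-submodule $V\subset C^\infty(X)^I$ whose elements are supported on fixed orbits is zero.
\end{lemma}

\begin{proof}
Suppose the evaluation $ev_x$ is nonzero on $V$. Moving $x$ by $I$, we may assume that $\sigma_x$ fixes the standard apartment pointwise. It then acts on $\mathbf G_{ad}$ by an element $t\in T_{ad}$ of order two. Let $\alpha$ be a simple root and let $n_\alpha$ be the usual representative of $s_\alpha$. The chambers on the $\alpha$-panel of $\C$ form a projective line, on which $\sigma_x$ is multiplication by $\alpha(t)$.

If $\alpha(t)=1$, the root $SL_2$ lies in $G_x$. So $ev_x\circ T_\alpha=q\,ev_x$ and $ev_{n_\alpha^{-1}x}=ev_x$.

If $\alpha(t)=-1$, only $\C$ and $n_\alpha\C$ are fixed. For $f\in V$, the function $(T_\alpha+1)f$ is constant on the panel and vanishes on the other $q-1$ chambers. So $ev_x\circ T_\alpha=-ev_x$ and $ev_{n_\alpha^{-1}x}=-ev_x$.

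Thus $ev_x$ is a common eigenvector of the $T_\alpha$, and its eigenvalues determine $t$. The points $n_\alpha^{-1}x$ give proportional functionals, so $t$ is $W$-invariant.

Choose $\alpha$ with $\alpha(t)=-1$. Since $s_\alpha t=t$, the element $\alpha^\vee(-1)$ is central, and it lies in $\mathbf Z^-$. By (Z) it equals $\zeta(-1)$ for some $\zeta\in X_*(\mathbf Z^-)$. Then $\lambda=(\alpha^\vee+\zeta)/2$ lies in $Y$ and $\lambda-\sigma_x\lambda=\zeta$. As $\sigma_x(n_\alpha)=n_\alpha\alpha^\vee(-1)$, we get $n_\alpha\lambda(-1)\in G_x$. Hence $n_\alpha^{-1}x\in Ix$, which contradicts $ev_{n_\alpha^{-1}x}=-ev_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $\sigma$ is trivial on $\mathbf G_{ad}$, then $\mathbf X$ is a single $\mathbf T$-orbit and both claims are clear. Otherwise we use induction on the semisimple rank.

By induction $\He M^\circ$ contains $M_L$ for all $L\neq G$. By Lemma \ref{push}, its annihilator in the dual space $C^\infty(X)^I$ is supported on fixed orbits. Lemma \ref{nocusp} gives $\He M^\circ=M$.

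There are finitely many $B$-orbits on $X$, and each contains a point $x$ with $\sigma_x(T)=T$ \cite{HW}. They filter $M\cong S(X)_U^{T^0}$. The piece attached to $x$ is $\Theta\otimes_{\CC[Y^{\sigma_x}]}\chi$ for a character $\chi$. This is the ring of functions on a coset of the subtorus of $\check T$ with Lie algebra $\{\nu\mid\sigma_x\nu=-\nu\}$. So an associated prime $\mathfrak q$ defines a coset of a subtorus $A$, of dimension at most the rank of $\mathbf X$. Suppose the dimension is smaller.

Choose a generic real $\nu\in\mathrm{Lie}\,A$. The element $(q-z^{-1})\tau_\alpha$ lies in $\He$ and has square $(q-z^{-1})(q-z)$. If $\langle\nu,\alpha^\vee\rangle\neq0$, this square is not in $\mathfrak q$, so $s_\alpha\mathfrak q$ is also associated. We may therefore assume that $\nu$ is dominant. Let $P=LU_P$ be its parabolic. An orbit can contribute to $M_{\mathfrak q}$ only if $\sigma_x\nu=-\nu$, and then $x\in X_L$. Hence $M_{\mathfrak q}=(M_L)_{\mathfrak q}$. By induction $L=G$, so $A$ is central.

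Let $f\in M$ have annihilator $\mathfrak q$. Then $\He f$ is finitely generated over $\CC[X_*(\mathbf Z)]$, so $l_\sigma$ is bounded on the supports of its elements. By Lemma \ref{push}, $\He f$ is orthogonal to $1_{Ix}$ for every orbit that is not fixed. Lemma \ref{nocusp} gives $f=0$, a contradiction.
\end{proof}

\section{The rank one computation}

In this section we prove Theorem \ref{B}. Now $\mathbf G$ is self-dual and $\sigma$ is a Chevalley involution. Since $\mathbf Z^-=\mathbf Z$, Theorem \ref{A} applies. It shows that $M$ is torsion free. The orbits that are not open contribute torsion to $M/M^\circ$, so
\begin{equation}\label{lattice}
M=\He M^\circ\subset K\otimes_\Theta M^\circ.
\end{equation}
It remains to compute the operators $\tau_\alpha$ on the right side.

Changing the base point, we may assume that $\sigma$ inverts $\mathbf T$ and acts on each simple root $SL_2$ by $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\left(\begin{smallmatrix}d&c\\b&a\end{smallmatrix}\right)$. Embed $\mathbf X$ in $\mathbf G$, with the action $g\cdot x=gx\sigma(g)^{-1}$. Then $X_T=T$. Let $\delta_B$ be the modulus character, and put
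$$\Psi f(t)=\delta_B(t)^{-1/4}\int_Uf(u\cdot t)\,du.$$
The integral converges because $U$-orbits are closed. The map $\Psi$ turns $\theta_\lambda$ into translation of supports by $\lambda(\varpi)^2$. It identifies $M^\circ$ with $S(T)^{(T^0)^2}$, and by (\ref{lattice}) it is injective on $M$.

Fix a simple root $\alpha$ and a nonsquare unit $\epsilon$. For $c\in F^\times$, let $u(c)$ translate supports by $\alpha^\vee(c)^{-1}$. Let $u'(c)$ be $u(c)$ followed by multiplication by the Hilbert symbol $(\alpha(t),c)_F$. These operators commute, and $u(\varpi)^2=u'(\varpi)^2=z^{-1}$. For $v=u,u'$ put
$$L(v)=\Big(1-q^{-1/2}v(\varpi)\tfrac{1+v(\epsilon)}2\Big)^{-1}.$$

\begin{lemma}\label{rankone}
Let $f\in M^\circ$ be an eigenvector of $u(\epsilon)$ and $u'(\epsilon)$, and let $n\in\{0,1,2\}$ be the number of these eigenvalues equal to $-1$. Suppose that $\val\alpha(t)=n$ on the support of $f$. Then $g=L(u)L(u')f$ satisfies $\tau_\alpha g=z^{-1}g$.
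\end{lemma}

\begin{proof}
Let $L$ be the Levi subgroup of $\alpha$, let $t\in T$ and put $d=\alpha(t)$. The characteristic function of $\mathbf L(O)\cdot t$ defines $f_t\in M_L$ with $T_\alpha f_t=qf_t$. If $k\in SL_2(O)$ has bottom row $(y,x)$, then the $T$-component of $k\cdot t$ is $t\,\alpha^\vee(x^2-dy^2)^{-1}$. The invariant measure on the open orbit of $X_L$ is $\delta_{B\cap L}(t)^{-1/2}du\,dt$. It follows that $\Psi f_t$ is a positive multiple of $\zeta_d(u)1_{t(T^0)^2}$, where
$$\zeta_d(\mu)=\int_{O^2\setminus\varpi O^2}\mu(x^2-dy^2)\,|x^2-dy^2|^{-1/2}\,dx\,dy.$$
This depends only on $d$ modulo squares of units.

Let $\mu$ be a character with $\mu^2$ unramified, and let $\eta_d=(d,\cdot)_F$. Suppose that $\val d$ is the number of ramified characters among $\mu,\mu\eta_d$. We claim that, for a constant $c_d>0$,
$$\zeta_d(\mu)=c_d\,(1-q^{-1}\mu(\varpi)^2)\,L(\tfrac12,\mu)\,L(\tfrac12,\mu\eta_d).$$
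If $\val d\leq1$, then $O[\sqrt d]$ is a maximal order. The integral over all of $O^2$ is an unramified Tate integral for $F[\sqrt d]$, and removing $\varpi O^2$ gives the first factor.

If $d=\varpi^2d'$ with $d'$ a unit, both $L$-factors are $1$. The region where $x$ is a unit contributes $1-q^{-1}$. The sum of the quadratic character of $x^2-d'$ over the residue field is $-1$, so the rest contributes $-(1-q^{-1})q^{-1}\mu(\varpi)^2$. This proves the claim.

Decomposing $f$ according to the class of $d$, we see that $(1-q^{-1}z^{-1})g$ lies in $M$ and that $T_\alpha$ acts on it by $q$. By (\ref{tau}) this means $\tau_\alpha g=z^{-1}g$.
\end{proof}

There is a parallel formula in $\Gamma$. Put $\mathsf Le^\nu=e^\nu$ if $a=(\nu,\alpha)$ is an integer, and $\mathsf Le^\nu=(1-q^{-1/2}e^{-\alpha/2})^{-1}e^\nu$ otherwise. Substitution in (\ref{tau}) shows that (\ref{gamma}) is equivalent to
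\begin{equation}\label{CG}
\tau_\alpha(\mathsf Le^\nu)=z^{-\lceil a\rceil}\,\mathsf Le^\nu.
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
For $y\in Y$ and $\xi\in Y/2Y=X^*(\mathbf T)/2$, let $[y,\xi]$ be the function supported on $y(\varpi)T^0$ with value $(\xi(t_0),\varpi)_F$ at $y(\varpi)t_0$. These functions form a basis of $M^\circ$. With $\kappa=(\varpi,\varpi)_F$ we have
\begin{align*}
u(\varpi)[y,\xi]&=[y-\alpha,\xi],&u(\epsilon)[y,\xi]&=(-1)^{(\xi,\alpha)}[y,\xi],\\
u'(\varpi)[y,\xi]&=\kappa^{(y,\alpha)}[y-\alpha,\xi+\alpha],&u'(\epsilon)[y,\xi]&=(-1)^{(\xi+y,\alpha)}[y,\xi].
\end{align*}

Color the Dynkin diagram black and white so that neighbors have different colors. Choose an endomorphism $\beta$ of $Y/2Y$, with adjoint $\beta^*$, such that
$$\beta\alpha=0,\ \beta^*\alpha=\alpha\quad(\alpha\text{ black}),\qquad\beta\alpha=\alpha,\ \beta^*\alpha=0\quad(\alpha\text{ white}).$$
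This is possible because the simple roots are part of a basis of $Y/2Y$, and roots of the same color are orthogonal modulo $2$. Choose $\varrho\in Y$ with $(\varrho,\alpha)=1$ for all simple $\alpha$. Define a $\Theta$-linear bijection $j:\Gamma\otimes_\Theta\Gamma\to M^\circ$ by
$$j(e^{\nu_1}\otimes e^{\nu_2})=\kappa^{(\beta\xi,\xi)}[y,\xi],\qquad y_i=2\nu_i+\varrho,\quad y=y_1+y_2,\quad\xi=\beta y+y_2.$$

Let $\alpha$ be black. On this vector $u(\epsilon)=(-1)^{(y_1,\alpha)}$ and $u'(\epsilon)=(-1)^{(y_2,\alpha)}$. Subtracting $\alpha/2$ from $\nu_1$ does not change $\xi$, so it agrees with $u(\varpi)$. Subtracting $\alpha/2$ from $\nu_2$ adds $\alpha$ to $\xi$, and adds $(\xi,\alpha)$ to $(\beta\xi,\xi)$. So it agrees with $u'(\varpi)$ whenever $u'(\epsilon)=1$. For white $\alpha$ the same holds with the indices exchanged. Since $(y_i,\alpha)$ is even exactly when $a_i=(\nu_i,\alpha)$ is not an integer, in both cases
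$$j\circ(\mathsf L\otimes\mathsf L)=L(u)L(u')\circ j.$$

The number $n$ of Lemma \ref{rankone} counts the integers among $a_1,a_2$. The support condition $(y,\alpha)=n$ then reads $\lceil a_1\rceil+\lceil a_2\rceil=0$. For such a pair, $g=\mathsf Le^{\nu_1}\otimes\mathsf Le^{\nu_2}$ is fixed by $\tau_\alpha\otimes\tau_\alpha$, by (\ref{CG}). By Lemma \ref{rankone}, $\theta_{-\varrho}\,j(g)$ is fixed by $\tau_\alpha$. These vectors span over $K$. Hence $\theta_{-\varrho}\,j$ intertwines $\tau_\alpha\otimes\tau_\alpha$ with $\tau_\alpha$ for every $\alpha$, and the theorem follows from (\ref{lattice}).
\end{proof}

\begin{Remark}
The proof also shows that (\ref{gamma}) satisfies the braid relations. Indeed, a Coxeter relator $A$ in the operators (\ref{CG}) satisfies $A\otimes A=1$ and fixes $e^0$.
\end{Remark}

\section{The geometry of the fusion product}

In this section we use the notation of Subsection \ref{graded}. Let $\mathfrak X=\tilde\N\times\tilde\N\times\tilde\fr$, with points $(x_i,\fb_i)_{i\leq3}$. Put $\mu=x_1+x_2-x_3$ and $\tilde\Lambda=\mu^{-1}(0)$. Three commuting copies of $\HH$ act on $\mathcal T=H_*^{\bar R}(\tilde\Lambda)$. For representations $E_1,E_2$ of $W$, put
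$$\MM=\mathcal T\otimes_{W\times W}(E_1\boxtimes E_2).$$
This is a graded module over the third copy.

\begin{defn}
A representation of $W$ is \emph{small} if it is spanned by vectors $v$ with the following property. There is a homomorphism $y:\Z\Phi\to\Z/2$, depending on $v$, such that $s_\alpha v=-v$ for all roots $\alpha$ with $y(\alpha)=0$.
\end{defn}

Summands of small representations are small, and so are their restrictions to parabolic subgroups.

\begin{theorem}\label{geo}
If $E_1$ and $E_2$ are small, then $\MM[r^{-1}]\cong(\PP_{E_1}\star\PP_{E_2})[r^{-1}]$.
\end{theorem}

Forgetting $\fb_1,\fb_2$ maps $\tilde\Lambda$ onto
$$\Lambda=\{(x_1,x_2,\fb)\in\N\times\N\times\B\mid x_1+x_2\in\fb\}.$$
For an invariant locally closed $C\subset\Lambda$, define $\mathsf H(C)$ like $\MM$, using the preimage of $C$. The fibers of $\mathfrak X\to\ft$ are symplectic, with moment map $\mu$. So at a point with stabilizer $\fr_0\subset\fr$,
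\begin{equation}\label{moment}
d\mu\text{ maps the tangent space of the fiber onto }\fr_0^\perp.
\end{equation}
The same holds if $\tilde\N\times\tilde\N$ is replaced by a product of two orbits.

\subsection{The generic fiber}

Let $\delta\in\mathcal T$ be the class of the locus $\fb_1=\fb_2=\fb_3$. Let $\MM^\delta\subset\MM$ be the image of $\HH^{\otimes3}\delta\otimes(E_1\boxtimes E_2)$.

\begin{lemma}\label{generic}
The quotient of $\MM^\delta$ by its torsion is $\PP_{E_1}\star\PP_{E_2}$.
\end{lemma}

\begin{proof}
Use the anti-involution $\iota$ of $\HH$ that fixes $\AAA$ and all $s_\alpha$ to write $\MM=\mathcal T\otimes_{\HH\otimes\HH}(\PP_{E_1}\boxtimes\PP_{E_2})$. The three copies of $\AAA$ act equally on $\delta$. So $p\mapsto\delta\otimes p$ is a map $\PP_{E_1}\otimes_\AAA\PP_{E_2}\to\MM$, and its image generates $\MM^\delta$.

Now invert the nonzero elements of $\AAA^W$. By the localization theorem, $\mathcal T$ becomes the homology of the zero section $\B^3$, which is $\AAA\otimes_{\AAA^W}\AAA\otimes_{\AAA^W}\AAA$. The class $[\Delta]$ of the small diagonal is $\prod_{\alpha>0}\alpha^2$ times the diagonal idempotent. It generates this module and is fixed by $\tau_\alpha\otimes\tau_\alpha\otimes\tau_\alpha$.

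We have $[\Delta]=(\mathbf e\otimes\mathbf e\otimes1)\delta$, where $\mathbf e=\prod_{\alpha>0}(\alpha-r)$. For simple $\alpha$,
$$\mathbf e^{-1}\tau_\alpha\mathbf e=(r-\alpha)^{-1}(r-\alpha s_\alpha)=-\iota(\tau_\alpha).$$
Hence $\iota(\tau_\alpha)\otimes\iota(\tau_\alpha)\otimes\tau_\alpha$ fixes $\delta$. So our map intertwines $\tau_\alpha\otimes\tau_\alpha$ with $\tau_\alpha$, and it is generically onto. Both sides have rank $\dim E_1\dim E_2$ over $\AAA$, so it is generically bijective.
\end{proof}

It remains to prove that $\MM$ is torsion free and that $\MM[r^{-1}]=\MM^\delta[r^{-1}]$.

\subsection{The semistable locus}

\begin{lemma}\label{spherical}
Let $R$ be adjoint and let $E$ be irreducible and small. Then $\Spr_E$ is a shift of the intersection complex, with constant coefficients, of a spherical orbit.
\end{lemma}

\begin{proof}
Let $x$ lie in the open orbit of the support, and let $\mathfrak l$ be a Levi subalgebra in which $x$ is distinguished. By (S1), $H^*(\B^L_x)$ has a small constituent.

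Consider one simple factor of $\mathfrak l$, of rank $\ell$. The roots with $y(\alpha)=0$ are those of the fixed algebra of an involution. That algebra has dimension at least $|\Phi^+|$, so it has at least $(|\Phi^+|-\ell)/2$ positive roots. Their product divides every polynomial that is anti-invariant under their reflections. Thus a small irreducible representation has $b\geq(|\Phi^+|-\ell)/2$. By Lemma \ref{numbers}(1) every factor is of type $A_1$. Now apply (S3).
\end{proof}

Let $R$ be adjoint. Call a regular dominant weight $\eta$ \emph{generic} if no $W$-conjugate of it is orthogonal to a fundamental weight of the derived group of a standard Levi subgroup. Let $v_\fb\in V_\eta$ be a highest weight vector for $\fb$. A point of $\Lambda$ is \emph{unstable} if, for some cocharacter $\lambda$, both $\lambda(t)x_i$ have limits and $\lambda(t)v_\fb\to0$ as $t\to0$. Let $\Lambda^{ss}$ be the set of the remaining points.

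For generic $\eta$ all stabilizers on $\Lambda^{ss}$ are finite. Otherwise a point of a closed orbit would be fixed by a cocharacter, and hence by the connected center of a proper Levi subgroup. That center acts nontrivially on $v_\fb$, so the point would be unstable.

\begin{prop}\label{ss}
Let $E_1,E_2$ be irreducible and small, and let $\eta$ be generic. There is a finite $W$-set $\Sigma$ such that $\mathsf H(\Lambda^{ss})=\CC[\Sigma][r]$, with $\CC[\Sigma]$ in a single even degree $d$. Moreover:
\begin{enumerate}
\item The restriction $\MM_d\to\CC[\Sigma]$ is $W$-equivariant.
\item Every weight $s\in\ft$ of $\mathsf H(\Lambda^{ss})$ at $r=1$ is real, and $\langle\eta,s\rangle\leq-|\eta|/\sqrt2$.
\item If $R$ is simple and $N$ is distinguished, then $\CC[\Sigma]$ and $H^*(\B_N)\otimes\sgn$ have no common constituent.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline{\OO}_i$ be the support of $\Spr_{E_i}$. By Lemma \ref{spherical}, $\dim\OO_i\leq\dim\fb$. Take orbits $\OO_i'\subset\overline{\OO}_i$. By (\ref{moment}), the part of $\Lambda^{ss}$ over $\OO_1'\times\OO_2'$ is smooth over $\ft$, of relative dimension
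$$\dim\OO'_1+\dim\OO'_2+2|\Phi^+|-\dim R\leq\dim R.$$
Since stabilizers are finite, this part is empty unless $\OO_i'=\OO_i$ and $\dim\OO_i=\dim\fb$ for both $i$.

Let $\mathcal M$ be the quotient by $R$ of the part of $\Lambda^{ss}$ over $\overline\OO_1\times\overline\OO_2$. We have shown that it is \'etale over $\ft$. It is also projective over the cone $(\overline\OO_1\times\overline\OO_2)/\!/R$, so every point has a limit under scaling. The limit lies over $0\in\ft$ and is an attracting fixed point. Its basin is open and maps isomorphically onto $\ft$. Therefore $\mathcal M=\Sigma\times\ft$ for a finite set $\Sigma$, and $\mathsf H(\Lambda^{ss})=\CC[\Sigma][r]$.

Suppose that $x_1+x_2$ is conjugate to a regular element of $\ft$ on which no conjugate of a fundamental weight vanishes. Then no proper parabolic subalgebra contains both $x_i$, so $(x_1,x_2,\fb)$ is semistable for each of the $|W|$ choices of $\fb$. On this dense open part of $\mathcal M$ the group $W$ acts by deck transformations. This defines the action on $\Sigma$ and proves (1).

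A point $(x_1,x_2,\fb)$ over $0\in\ft$ is fixed by $(s,1)$ for a rational semisimple $s$. The weight of the corresponding component is the image of $s$ in $\fb/[\fb,\fb]$. By semistability there is an equivariant polynomial map $\varphi:\fr^2\to V_{m\eta}^*$, with $m>0$ and homogeneous of some degree $n$, such that $\langle\varphi(x_1,x_2),v_\fb^m\rangle\neq0$. Invariance under $s$ gives $n+m\langle\eta,s\rangle=0$. Since $m\eta$ is a weight of $\mathrm{Sym}^n(\fr^2)$, we have $m|\eta|\leq\sqrt2\,n$. This proves (2).

For (3) we may assume that $\Sigma$ is nonempty. This excludes type $A_\ell$ with $\ell\geq2$, where $\dim\OO_i\leq(\ell+1)^2/2<\dim\fb$. Generically $\mathcal M/W$ is $(\OO_1\times\OO_2)/R$, which is irreducible. So $\Sigma=W/W'$ for a subgroup $W'$, and as graded rings
$$\CC[\OO_1\times\OO_2]^R=\CC[\Sigma\times\ft]^W=\CC[\ft]^{W'}.$$
Here one inclusion is pullback. For the other, an element of the right side is a rational function on the smooth variety $\OO_1\times\OO_2$ that is integral over $\CC[\fr]^R$, so it is regular.

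We compute the Hilbert series $P(t)$ of this ring in two ways. Each $\CC[\OO_i]$ is multiplicity free. Its highest weights form a saturated monoid, on which the degree $d_i$ is additive. So $P(t)=\sum t^{d_1(\lambda)+d_2(\lambda^*)}$, where $\lambda$ runs over the points of a lattice in a cone of dominant weights. The cone has dimension $\ell$, the order of the pole at $t=1$. By Stanley's reciprocity theorem \cite{St}, $(-1)^\ell P(1/t)$ is the same sum over the interior points.

An interior point is regular dominant, so $(\lambda,\rho)\geq|\rho|^2$. Roots have height at most $h-1$, so $(\lambda,\rho)\leq(h-1)d_1(\lambda)$, and similarly for $\lambda^*$ and $d_2$. Hence all exponents in $(-1)^\ell P(1/t)$ are at least $2\lceil|\rho|^2/(h-1)\rceil$.

By Molien's formula, $(-1)^\ell P(1/t)$ is also $t^\ell$ times the Hilbert series of the polynomials on which $W'$ acts by $\sgn$. If $E\otimes\sgn$ occurs in $\CC[W/W']$, there is such a polynomial of degree $b(E)$. So $b(E)+\ell\geq2\lceil|\rho|^2/(h-1)\rceil$, and (3) follows from Lemma \ref{numbers}(2).
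\end{proof}

\subsection{The unstable strata}

Let $P\subset R$ be a standard parabolic with Levi subgroup $L$ and nilradical $\fu$. A subscript $L$ denotes the objects attached to $L$ and to the restrictions of the $E_i$. The center of $L$ acts trivially on $\tilde\Lambda_L$, so $\mathsf H_L=\mathsf H_{L_{ad}}\otimes\CC[\mathfrak z(\mathfrak l)]$. Semistability on $\Lambda_L$ refers to $L_{ad}$. Put
$$\tilde\Lambda^P=\{(x_i,\fb_i)\in\mathfrak X\mid x_1,x_2,x_3\in\fp,\ \mu\in\fu\}.$$
The orbits of $P^3$ on $\B^3$ divide it into affine bundles over $\tilde\Lambda_L$. The usual formula for parabolic restriction of $\Spr$ and $\Gr$ gives
$$H^{\bar P}_*(\tilde\Lambda^P)=\CC[W^3]\otimes_{W_L^3}\mathcal T_L,$$
where the $\HH_L^{\otimes3}$-submodule $\mathcal T_L$ comes from the closed piece.

Define $\Eis_P:H^{\bar P}_*(\tilde\Lambda^P)\to\mathcal T$ as the refined Gysin map for $0\in\fu$, followed by direct image along $R\times^P(\tilde\Lambda^P\cap\tilde\Lambda)\to\tilde\Lambda$. Both operations are pulled back from the base $\fr^3$, so $\Eis_P$ is $\HH^{\otimes3}$-linear. It takes $\delta_L$ to $\delta$. It induces a map $\Eis_P:\CC[W]\otimes_{W_L}\MM_L\to\MM$.

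\begin{prop}\label{us}
Let $E_1,E_2$ be small and let $\eta$ be generic. Then $\MM$ is concentrated in even degrees, and $\MM\to\mathsf H(\Lambda^{ss})$ is onto. Its kernel $\MM^{us}$ has a finite filtration by graded $\AAA$-submodules, with subquotients of the form $\mathsf H_L(\Lambda_L^{ss})$, $L\neq R$. Here $\AAA$ acts through a twist by an element of $W$. Moreover $\MM^{us}\subset\sum_{P\neq R}\mathrm{Im}\,\Eis_P$.
\end{prop}

\begin{proof}
We recall the instability stratification \cite{Ke}, \cite[\S2.1]{HL}. The instability of a point is the maximum over $\lambda$ of the order of vanishing of $\lambda(t)v_\fb$, divided by $|\lambda|$. It is upper semicontinuous.

An unstable stratum has the form $S=R\times^PS^+$, where $P\neq R$ is the parabolic of an optimal cocharacter $\lambda$. The set $S^+$ is defined by three conditions: $x_1,x_2\in\fp$; the flag $\fb$ lies in a given $P$-orbit $\B_w$; and the limit under $\lambda$ lies in $\Lambda_L^{ss}$, for the induced polarization, which is again generic. Stabilizers of points of $S^+$ lie in $P$. Every other point with $x_1,x_2\in\fp$ and $\fb\in\overline{\B}_w$ is strictly more unstable.

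Let $C\subset\tilde\Lambda^P$ be the part over $\Lambda^{ss}_L$ with $\fb_3\in\B_w$. It is a union of attracting bundles for $\lambda$, and the zero set of $\mu:C\to\fu$ is the preimage of $S^+$. At a $\lambda$-fixed point of $C$, the image of $d\mu$ contains $\fp^\perp=\fu$, by (\ref{moment}). So on each attracting fiber, $\mu$ is a submersion between affine spaces with contracting $\mathbb G_m$-actions, and its zero set is an affine space. The Gysin map is therefore bijective on the homology of each bundle, and hence on that of $C$. This gives
$$\mathsf H(S)\cong\mathsf H_L(\Lambda_L^{ss})$$
up to an even shift. These groups are even by Proposition \ref{ss}. So the long exact sequences of the stratification break into short ones, which proves all but the last assertion.

Apply this to $L$. A class in $\mathsf H_L(\Lambda^{ss}_L)$ lifts to $\MM_L$, which is the contribution of $\B_w$ to $\tilde\Lambda^P$. By evenness it extends over $\overline\B_w$. The image of the extension under $\Eis_P$ is supported on $S$ and on strictly more unstable strata, and it restricts to the given class on $S$. Descending induction on the instability finishes the proof.
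\end{proof}

\begin{proof}[Proof of Theorem \ref{geo}]
We show by induction on the semisimple rank that $\MM$ is torsion free and $\MM[r^{-1}]=\MM^\delta[r^{-1}]$. This is clear for a torus. By Propositions \ref{ss} and \ref{us}, $\MM$ is free over $\CC[r]$. By the K\"unneth formula we may assume that $R$ is simple and adjoint, and that the $E_i$ are irreducible.

\textbf{Step 1.} Let $V$ be a finite dimensional $\HH$-module with $r=1$. Suppose that for every generic $\eta$, its weights occur in $\mathsf H(\Lambda^{ss})$ and its $W$-types occur in $\CC[\Sigma]$. Then $V=0$.

Indeed, the inequality of Proposition \ref{ss}(2) extends by continuity to all dominant $\eta$. So (S2) applies to each constituent of $V$, and this contradicts Proposition \ref{ss}(3).

\textbf{Step 2.} Let $Q$ be the quotient of $\MM/\MM^\delta$ by its $r$-torsion. By induction, the images of all $\Eis_P$ with $P\neq R$ vanish in $Q$. By Proposition \ref{us}, $Q$ is a quotient of $\mathsf H(\Lambda^{ss})$ as a graded $\AAA$-module. Thus $Q=Q_d[r]$, and $Q_d$ is a quotient of the $W$-module $\CC[\Sigma]$. Step 1 gives $Q=0$.

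\textbf{Step 3.} Let $J\subset\MM$ be the torsion submodule. For all but finitely many $s\in\ft$, the roots with $\alpha(s)\in\{0,\pm1\}$ lie in a proper Levi subgroup $L$. After conjugation, $L$ is standard. The fixed points of $(s,1)$ in $\tilde\Lambda$ and in $\tilde\Lambda^P$ then coincide, and the Euler class of $\fu$ is nonzero at $(s,1)$. By the localization theorem, $\AAA^{W_L}\otimes_{\AAA^W}\MM$ agrees near $(s,1)$ with $\CC[W]\otimes_{W_L}\MM_L$, which is torsion free by induction.

So $J$ is supported on finitely many lines, none of them in $r=0$. Hence $J/rJ$ is a finite dimensional submodule of $\MM/r\MM$. The module $\MM^{us}/r\MM^{us}$ has no nonzero finite dimensional $\AAA$-submodule, because its subquotients in Proposition \ref{us} are free over $\CC[\mathfrak z(\mathfrak l)]$. So $J/rJ$ embeds in $\CC[\Sigma]$. It follows that $J=J_d[r]$, that $J$ embeds in $\mathsf H(\Lambda^{ss})$, and that $J_d$ embeds $W$-equivariantly in $\CC[\Sigma]$. Step 1 gives $J=0$.

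Lemma \ref{generic} now completes the proof.
\end{proof}

\section{Determining the multiplicities}

In this section we prove Theorems \ref{C} and \ref{D}. Write $s=s_c\,q^{s_0}$, with $s_c\in\check T$ compact and $s_0$ real. Let $R$ be the centralizer of $s_c$ in $\check G$, with Weyl group $W_R$. It is connected, because $\check G$ has simply connected derived group. A hat denotes completion at the central character $s$ of $\He$, or at the central character $s_0$ of $\HH/(r-1)$.

We use Lusztig's reduction theorems \cite{L1}, \cite[\S2.1]{So}. Let $e\in\hat\Theta$ be the idempotent of $W_Rs$. There is an isomorphism $e\hat\He e\cong\hat\HH$ with $\theta_\lambda\mapsto\lambda(s_c)q^\lambda$ and $\tau_w\mapsto\tau_w$. The algebra $\hat\He$ is a matrix algebra over it, with matrix units of the form $\tau_ue\tau_v^{-1}$. In particular, the functor $V\mapsto e\hat V$ commutes with $\star$.

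Let $E_s$ be the fiber at $s_c$ of the $\CC[Y]$-module $\CC[\frac12Y]$, with the natural action of $W_R$ twisted by $\sgn$. If $\alpha$ is a root of $R$ and $(\nu,\alpha)\in\Z$, then $s_\alpha e^\nu=-e^\nu$ in $E_s$. So $E_s$ is small.

\begin{lemma}\label{local}
The module $\Gamma$ is projective, and $e\hat\Gamma\cong\hat\PP_{E_s}$.
\end{lemma}

\begin{proof}
Each orbit of $Y\rtimes W$ on $\frac12Y$ spans a direct summand of $\Gamma$. It contains a point $y$ with $-1\leq(y,\alpha)\leq0$ for all positive roots. By (\ref{gamma}), $T_we^y$ is a nonzero multiple of $e^{wy}$ for every $w\in W$. So $e^y$ generates the summand.

The affine generator attached to a highest root $\varphi$ is a multiple of $T_{s_\varphi}^{-1}\theta_\varphi$. Hence $e^y$ is an eigenvector of the finite Hecke algebra $\He_y$ of the affine simple reflections fixing $y$. These reflections generate the stabilizer of $y$, because $Y$ modulo the root lattice is torsion free. Comparing ranks over $\Theta$, we see that the summand is induced from a character of $\He_y$. So it is generated by an idempotent of $\He_y$.

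It remains to compare the multiplicities of the two projective modules against a simple $\hat\HH$-module $V$. Replacing $q$ by $q^t$ in the reduction isomorphism gives a continuous family of modules $V_t$, $0\leq t\leq1$, with $V_0=\Ind_{Y\rtimes W_R}^{Y\rtimes W}(s_c\otimes V)$; see \cite[\S4]{So}. The dimension of $\Hom(\Gamma_t,V_t)$ is a sum of ranks of idempotents, so it is constant. Rescaling $e^\nu$ by $(-1)^{(2\nu,\varrho)}$ identifies $\Gamma_0$ with $\CC[\frac12Y]\otimes\sgn$. So the dimension is that of $\Hom_{W_R}(E_s,V)$, as required.
\end{proof}

The restriction of $e\nabla_N$ to $W_R$ is $H^*(\B^R_N)\otimes\sgn$, where $\B^R_N$ is the Springer fiber for $R$. Therefore
\begin{equation}\label{wh}
\Wh_N\cong\Hom_{W_R}(E_s\otimes\sgn,H^*(\B^R_N)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}]
Put $E=E_s$ and $E'=E\otimes\sgn$. By Theorem \ref{B}, Lemma \ref{local} and Theorem \ref{geo}, we have $e\hat M\cong\hat\MM$ with $E_1=E_2=E$. If $a:\fr\times\fr\to\fr$ is addition, base change gives
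$$\MM=\Ext^*_{\bar R}(a_!(\Spr_E\boxtimes\Spr_E),\Gr),\qquad\PP_E=\Ext^*_{\bar R}(\Gr_E,\Gr).$$

The Fourier transform turns additive convolution into tensor product. It exchanges $\Gr$ and $\Spr$, twisting the $W_R$-action by $\sgn$. Since $\Gr$ restricts to $\Spr$ on $\N$, we get
$$\MM\cong\Ext^*_{\bar R}(\Spr_{E'}\otimes\Spr_{E'},\Spr),\qquad\PP_E\cong\Ext^*_{\bar R}(\Spr_{E'},\Spr).$$
The resulting action of $\HH$ on $\Spr$ is the Iwahori--Matsumoto twist of the earlier one \cite{EM}. It is the action used in the Deligne--Langlands parametrization, where the Steinberg module corresponds to the regular orbit.

Now apply the localization theorem at $(s_0,1)$, as in \cite{L2,EM}. It replaces $\N$ by $V_s$, the group by $\check G_s$, and $\Spr$ by the direct image from the fixed locus of $\tilde\N$. This is compatible with tensor products, since restriction to $V_s$ is monoidal. The complex $\Spr_s$ is a sum of $|W/W_R|$ copies of that direct image, which accounts for the matrix algebra.

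After completion, the summand that replaces $\Spr_{E'}$ is determined by the projective module it represents. That module is $\hat\Gamma$. Since $\Ext^*(IC_\pi,\Spr_s)$ is the projective cover of $\pi$, the summand is $\WW_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
We work with $\check G_s$-equivariant mixed Hodge modules on $V_s$, and write $\mathsf F(\mathcal P)=\Ext^*_{\check G_s}(\mathcal P,\Spr_s)$ for the Ext groups of the underlying complexes. Pure will mean pure of weight $0$. We use three facts.
\begin{itemize}
\item The finitely many orbits on $V_s$ have contracting transversal slices, so pure complexes have pure stalks and costalks.
\item Consequently, if $\mathcal P$ has pure stalks, the spectral sequence of the orbit stratification for $\mathsf F(\mathcal P)$ degenerates, and $\mathsf F(\mathcal P)$ is pure.
\item $\mathsf F$ kills every simple equivariant perverse sheaf that does not occur in $\Spr_s$, because it has a different cuspidal support \cite{L3,LY}. So $\mathsf F$ takes pure complexes to projective modules.
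\end{itemize}

The complex $\mathcal P^0=\WW_s\otimes\WW_s$ has pure stalks, so it has weights at most $0$. Choose a finite weight tower \cite{Bon}, that is, triangles
$$\mathcal P^i\to\mathcal S^i\to\mathcal P^{i+1}\xrightarrow{+1}$$
with $\mathcal S^i$ pure and $\mathcal P^{i+1}$ of weights at most $0$. If $\mathcal P^i$ has pure stalks, the connecting maps on stalks vanish by weights, and so $\mathcal P^{i+1}$ has pure stalks. By induction this holds for all $i$. Hence the stalks of $\mathcal S^\bullet$ resolve those of $\mathcal P^0$. For the same reason, $\mathsf F(\mathcal S^\bullet)$ is a projective resolution of $\mathsf F(\mathcal P^0)$. By Theorem \ref{C}, it computes $\Ext^*_G(S(X),-)$ on modules with central character $s$.

The complex $\Hom(\mathsf F(\mathcal S^\bullet),\pi)$ is the complex of multiplicity spaces of $IC_\pi$ in $\bigoplus_k{}^pH^k(\mathcal S^\bullet)$. In the spectral sequence
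$$E_1^{i,k}={}^pH^k(\mathcal S^i)\Rightarrow{}^pH^{i+k}(\mathcal P^0)$$
the term $E_1^{i,k}$ has weight $k$. So $E_2^{i,k}=\mathrm{gr}^W_k\,{}^pH^{i+k}(\mathcal P^0)$, which proves (1).

Suppose that $\nabla_{N,\chi}\neq0$. For a pure complex $\mathcal S$, consider the natural map
$$\Hom_{A_N}(\chi,H^*(\mathcal S)_N)\to\Hom(\mathsf F(\mathcal S),\nabla_{N,\chi}).$$
It is bijective for summands of $\Spr_s$, by Yoneda's lemma. For any other simple $\mathcal S$, both sides vanish. Indeed, if $\chi$ occurred in the stalk, the orbit of $N$ would make a nonzero contribution to $\mathsf F(\mathcal S)$. So $\Hom(\mathsf F(\mathcal S^\bullet),\nabla_{N,\chi})$ is a resolution of $\Hom_{A_N}(\chi,H^*(\mathcal P^0)_N)$. Finally $H^*(\WW_s)_N=\Wh_N$, again by Yoneda's lemma. This proves (2).
\end{proof}

\section{Examples}

Write $m(\pi)=\dim\Hom_G(S(X),\pi)$.

\subsection{The central character of the trivial representation}

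Here $V_s=\CC^\Delta$, where $\Delta$ is the set of simple roots. The irreducible modules $\pi_J$, $J\subset\Delta$, correspond to the constant sheaves on the coordinate subspaces. The module $\pi_\Delta$ is the Steinberg module and $\pi_\varnothing$ is trivial. These sheaves are closed under tensor product, so all higher Ext groups vanish.

Let $n_J$ be the number of $W_J$-orbits on $Y/2Y$. By (S1) and (\ref{wh}), it is the dimension of $\Wh_N$ for $N$ generic in $\CC^J$. Hence
$$m(\pi_J)=\sum_{J'\supset J}(-1)^{|J'\setminus J|}\,n_{J'}^2.$$

For $GL_n$, the Steinberg representation has total multiplicity $(n+1)^2$. For the trivial representation and $n=2,3,4$ the formula gives
$$16-9=7,\qquad64-2\cdot36+16=8,\qquad256-3\cdot144+2\cdot64+81-25=8.$$
These are the numbers of classes of nondegenerate quadratic forms over $F$, as they must be.

\subsection{$\mathbf G=E_8$}

The group $W$ has orbits of sizes $1,120,135$ on $Y/2Y$. In the notation of \cite{Ca},
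$$\CC[Y/2Y]=3\phi_{1,0}+\phi_{35,2}+2\phi_{84,4}+\phi_{50,8}.$$
Consider discrete series with $s_c=1$. The Steinberg representation has multiplicity $9$.

For $N$ of type $E_8(a_3)$ we have $A_N=\Z/2$, and $\Wh_N$ is trivial of dimension $4$. The generic member of the packet has multiplicity $16$, and the other member is not distinguished.

For $N$ of type $E_8(b_4)$ we again have $A_N=\Z/2$. Now $\phi_{50,8}$ is the Springer representation of the nontrivial character, so both characters occur in $\Wh_N$. Both members of this packet are distinguished.

\end{document}
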